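\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
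\newcommand{\eps}{\varepsilon}

\title{The sharp well-posedness threshold for fractional SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study SDEs with additive fractional Brownian noise of any Hurst parameter $H\in(0,\infty)\setminus\N$ and drift in $L^q_tB^\alpha_{p,\infty}$. Above an explicit threshold for $\alpha$ we prove strong existence, path-by-path uniqueness, stability, Malliavin differentiability and the existence of a flow of diffeomorphisms. Below it, we show that uniqueness fails in every dimension $d\ge2$. For $H>1$ and H\"older drifts, the familiar condition $\alpha>1-1/(2H)$ improves to $\alpha>\max\{1/2,1-1/H\}$. For $L^q_tL^p_x$ drifts and $H<1/2$, the conjecture of Galeati and Gerencs\'er that subcriticality implies strong well-posedness is true for $p\geq2$ and false in general.
\end{abstract}

\tableofcontents

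\section{Introduction}

Let $B^H$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(0,\infty)\setminus\N$, and consider the equation
\begin{equation}\label{eq:SDE}
X_t=x+\int_0^t b_r(X_r)\,\dd r+B^H_t,\qquad t\in[0,1].
\end{equation}
The noise makes \eqref{eq:SDE} well-posed for drifts far outside the Lipschitz class. This is classical for Brownian motion \cite{Zvo,Ver,KR,Davie}, and was extended to fBm in \cite{NO,CG,Le,Ger}. Galeati and Gerencs\'er \cite{GG} developed a solution theory for $b\in L^q_tC^\alpha_x$ in the whole range predicted by scaling, provided that $q\le2$.

Here we remove the restriction on $q$, allow any spatial integrability, and find the exact threshold. It is in general not the one predicted by scaling, and for $H>1$ it is not the one suggested by the existing results either.

As in \cite{GG}, the main task is to show that $L_t=\int_0^t\nabla b_r(X_r)\,\dd r$ has finite $\rho$-variation for some $\rho<2$, so that the linearisation of \eqref{eq:SDE} is a Young equation. We estimate $L$ by a bootstrap which uses neither stochastic sewing nor Girsanov's theorem.
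\begin{itemize}
\item[a)] Suppose that $L$ is small on short intervals. Then shifting the noise by a smooth function shifts the solution by almost the same function.
\item[b)] Integration by parts along such shifts shows that distinct time intervals give almost orthogonal contributions to $L$. An induction over time scales turns this into square-root cancellation, and $L$ turns out to be smaller than was supposed.
\end{itemize}

\subsection{Scaling heuristics and existing literature}

Write $B^\alpha_p=B^\alpha_{p,\infty}(\R^d)$. Throughout, $p\in[1,\infty]$, $q\in(1,\infty]$, $1/q+1/q'=1$, and
\begin{equation}\label{eq:nu}
\nu:=\min\Big\{\frac1{q'H}-\frac dp,\ \ \frac1{2(H\wedge1)}-d\Big(\frac1p-\frac12\Big)_+\Big\}.
\end{equation}
Heuristically, $\nu$ is the number of derivatives gained by integrating along the noise. Take a function of unit $L^q_tL^p_x$ norm which oscillates on the length scale $\ell$. In the worst case, the noise spends a time $\ell^{1/H}$ in a single cell of size $\ell$ and collects $\ell^{1/(q'H)-d/p}$ there. This is the first term of \eqref{eq:nu}, the one detected by scaling. Typically, however, the noise crosses a cell in time $\ell^{1/(H\wedge1)}$: for $H>1$ it has a velocity of order one. The contributions of the many crossings add up in the mean square sense, which gives the second term. Since one derivative of $b$ is needed, one expects the condition $\alpha>1-\nu$.

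\begin{example}\label{ex:holder}
Let $b\in L^q_tC^\alpha_x$, that is, $p=\infty$. The condition of \cite[Theorem 1.4]{GG} is $\alpha>1-1/(q'H)$ for $q\le2$. For $q\ge2$ it gives $\alpha>1-1/(2H)$, as in \cite{CG,Ger}. Hess-Childs and Rowan \cite{HR} proved that the latter cannot be improved for $H<1$ and $d=2$. For Lipschitz noises their counterexamples stop at $\alpha=1/2$. For $H>1$, our condition is
\[
\alpha>\max\Big\{\frac12,\ 1-\frac1{q'H}\Big\},
\]
which is strictly weaker than that of \cite{GG} for every $q>2$. If $H>2$, it is the full subcritical regime for all $q$. For integrated Brownian motion ($H=3/2$) and $q=\infty$, the exponent $2/3$, known from the more general kinetic systems of \cite{CdR}, is lowered to $1/2$.
\end{example}

\begin{example}\label{ex:lebesgue}
For $b\in L^q_tL^p_x$, the condition $\nu>1$ reads
\begin{equation}\label{eq:lebesgue}
\frac1q+\frac{Hd}p<1-H,\qquad Hd\Big(\frac1p-\frac12\Big)_+<\frac12-H.
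\end{equation}
Strengthening a conjecture of L\^e \cite{Le}, it was conjectured in \cite[Example 1.2]{GG} that the first inequality alone gives strong well-posedness. For $H>1/2$ this is ruled out by \cite{HR}. For $H<1/2$, the best uniqueness result is due to Butkovsky, L\^e and Matsuda \cite{BLM}. They obtain path-by-path uniqueness, stability and a H\"older semiflow under the first inequality and two conditions coming from Girsanov's theorem: $p\ge2Hd$, and a further one when $p\le(1-H)^{-1}$ and $q>2$. They ask whether this further condition can be replaced by the second inequality in \eqref{eq:lebesgue}, and leave open the case of $H\geq1/2$ with Sobolev drifts. Gu and Yu \cite{GY} prove strong existence, without uniqueness, for $H<1/2$ and all subcritical $2\le p,q<\infty$.
\end{example}

\subsection{Discussion of the main results}

Our standing assumption for the positive results is
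\begin{equation}\label{eq:A}
1-\nu<\alpha<1,\qquad b\in L^q_tB^\alpha_p.\tag{A}
\end{equation}
Larger values of $\alpha$ reduce to \eqref{eq:A} by Besov embedding. Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley blocks, let $b^n=\sum_{j\le n}\Delta_jb$, and let $\Phi^n_{s\to t}$ be the classical flow of \eqref{eq:SDE} with drift $b^n$.

We call the drift \emph{functional} in two cases. The first is $\alpha=0$ and $b\in L^q_tL^p_x$; then we take any Borel representative. The second is $\alpha>0$; then we take any Borel representative which equals $\sum_j\Delta_jb$ wherever this series converges absolutely. Otherwise the drift is called \emph{distributional}.

\begin{definition}\label{def:sol}
Fix a realisation of $B^H$ and a continuous path $X$ on $[s,1]$ with $X_s=x$. For a functional drift, $X$ is a \emph{solution} if $\int_s^1|b_r(X_r)|\,\dd r<\infty$ and $X_t=x+\int_s^tb_r(X_r)\,\dd r+B^H_t-B^H_s$. For a distributional drift, $X$ is a \emph{solution} if the paths
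\[
e^n_t:=X_t-x-\int_s^tb^n_r(X_r)\,\dd r-(B^H_t-B^H_s)
\]
have $2$-variation $O(2^{-n(1+\sigma)})$ for some $\sigma>0$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\geq 1$, assume \eqref{eq:A}, and let $m\in[1,\infty)$. Then:
\begin{enumerate}[label=\roman*)]
\item Almost surely, $\Phi^n_{s\to t}(x)$ and its gradient converge, locally uniformly in $(s,t,x)$. The limit $\Phi$ is a flow of $C^{1+\delta}_{\mathrm{loc}}$ diffeomorphisms for some $\delta>0$, it is adapted to the filtration of $B^H$, and $\sup_{s,x}\E\sup_t|\nabla\Phi_{s\to t}(x)|^m<\infty$.
\item Strong existence and path-by-path uniqueness hold: on an event of full probability, for all $(s,x)$, the path $\Phi_{s\to\cdot}(x)$ is the unique solution started from $x$ at time $s$.
\item If $\tilde\Phi$ is the flow of another drift $\tilde b\in L^q_tB^\alpha_p$, then
\[
\Big\|\sup_{t\in[s,1]}|\Phi_{s\to t}(x)-\tilde\Phi_{s\to t}(\tilde x)|\Big\|_{L^m}\lesssim|x-\tilde x|+\|b-\tilde b\|_{L^q_tB^{\alpha-1}_p},
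\]
with a constant depending on the drifts only through a bound on their norms.
\item $\Phi_{s\to t}(x)$ is Malliavin differentiable, and the Cameron--Martin norm of its derivative is bounded in $L^m$, uniformly in $(s,t,x)$.
\end{enumerate}
\end{theorem}

For $p=\infty$ and $q\le2$ the range of exponents is that of \cite[Theorem 1.4]{GG}. There, distributional equations are understood in the nonlinear Young sense. The two notions select the same solution, since both give the limit of smooth approximations. We do not revisit the applications to McKean--Vlasov equations, $\rho$-irregularity and transport equations given in \cite{GG}.

\begin{remark}
Several ingredients are borrowed. The moment bounds combine the John--Nirenberg argument of \cite{LeJN}, also used in \cite{BLM}, with the greedy partitions of \cite{CLL}. That finite spatial integrability improves the variation of additive functionals of fBm is a key observation of \cite{BLM}. For $H>1$, Lemma \ref{lem:averaged} is a nonlinear relative of the velocity averaging lemma \cite{GLPS}. A uniqueness threshold for ODEs in which the H\"older field, rather than the forcing, is random is studied in \cite{CHR}. Deducing path-by-path uniqueness from a regular flow follows \cite{Sha}, and the use of semicontinuous majorants follows \cite{Davie}.
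\end{remark}

\subsection{Counterexamples to uniqueness below the threshold}

\begin{theorem}\label{thm:counter}
Let $d\ge2$ and $\alpha<1-\nu$. There is a compactly supported $b\in L^q_tB^\alpha_{p,1}$, all of whose spatial derivatives are bounded on $[t,1]\times\R^d$ for every $t>0$, with the following property. On some filtered probability space there are an fBm $B^H$ with respect to the filtration and continuous adapted processes $X,Y$, with $X_0=Y_0=0$, which solve the equation on $[t,1]$ for every $t>0$ and are almost surely different.

If $\alpha\ge0$, then $\int_0^1(|b_r(X_r)|+|b_r(Y_r)|)\,\dd r<\infty$ almost surely, so pathwise uniqueness fails in the usual sense. For every $\alpha$, the estimate in Theorem \ref{thm:main} iii) fails for the family of regular drifts $b\one_{[t,1]}$, $t>0$.
\end{theorem}

The scheme of the construction, with alternating random shears, is that of \cite{HR}, which covers the second term of \eqref{eq:nu} for $p=\infty$. The main new point is the case $p<2$. There the drift lives on a very sparse set, and it acts only because the noise keeps returning to that set. Since $B^0_{p,1}\subset L^p\subset B^0_{p,\infty}$, the two theorems give the following.

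\begin{corollary}
Under \eqref{eq:lebesgue}, the conclusions of Theorem \ref{thm:main} hold for every $b\in L^q_tL^p_x$. If $d\ge2$ and either inequality in \eqref{eq:lebesgue} is strictly reversed, then pathwise uniqueness fails for some $b\in L^q_tL^p_x$.
\end{corollary}

Thus the condition $p\ge2Hd$ of \cite{BLM} is not needed, the question asked there has a positive answer, and the resulting condition is sharp. For $H<1/2$, the conjecture of \cite{GG} holds if $p\ge2$ or $Hd\ge1$. It fails, for instance, in $L^\infty_tL^1_x$ when $d\ge2$ and $\frac1{d+2}<H<\frac1{d+1}$.

\begin{remark}
We make no claim in the case $\alpha=1-\nu$. In dimension one, Theorem \ref{thm:main} holds but is not always optimal, because comparison arguments are available \cite{BM}. Our counterexamples depend on time, so autonomous drifts might allow a larger range.
\end{remark}

Section \ref{sec:apriori} contains the main estimate. Parts i), iii) and iv) of Theorem \ref{thm:main} are proved in Section \ref{sec:flow}, and part ii) in Sections \ref{sec:functional} and \ref{sec:distributional}. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}.

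\subsection{Preliminaries on fractional Brownian motion}

For $H<1$ we realise $B^H$ from a two-sided Brownian motion $W$ by the Mandelbrot--Van Ness formula, and we set $B^{H+1}_t=\int_0^tB^H_r\,\dd r$. This is no loss of generality, since the flows $\Phi^n$ are functionals of $B^H$. Let $\E_s$ denote conditional expectation with respect to the filtration $(\cF_s)$ of $W$. For $t\ge S\geq 0$,
\[
B^H_t=\E_SB^H_t+Z^S_t,\qquad Z^S_t=c_H\int_S^t(t-r)^{H-1/2}\,\dd W_r.
\]
A \emph{noise started at $S$} is a process $B=\gamma+Z^S$ on $[S,\infty)$, where $\gamma$ is deterministic and continuous. We use three facts.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} Conditionally on $\cF_s$, $s\ge S$, both $B^H$ and $B$ are noises started at $s$. Bounds that are uniform in $\gamma$ and in the initial point therefore hold conditionally.
\item\label{N2} For $k\in L^2$ put $g^k_t=c_H\int_S^t(t-r)^{H-1/2}k_r\,\dd r$. The $2$-variation of $g^k$ on $[S,S+u]$ is at most $Cu^H\|k\|_{L^2}$. Indeed, by scaling we may take $u=1$. Then $k\mapsto g^k$ is bounded into $W^{a,2}(0,1)$ for some $a\in(1/2,1)$, and such functions have finite $1/a$-variation \cite{FV}.
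\item\label{N3} Let $0\ne\psi\in C_c^\infty((0,3))$, $a\ge S$ and $g=\psi((\cdot-a)/\theta)$. Then $B=\tilde B+\zeta g$, where $\zeta\sim\mathcal N(0,c_\psi\theta^{2H}\Id)$ is independent of $\tilde B$. Indeed, $g=g^k$ for a multiple $k$ of the fractional derivative of $g$ of order $H+1/2$. One has $\|k\|_{L^2}^{-2}=c_\psi\theta^{2H}$ and takes $\zeta=\|k\|_{L^2}^{-2}\int k\,\dd W$.
\end{enumerate}

\subsection{Setup and notation}

\begin{itemize}
\item For $j\ge1$, $\Delta_jf$ has spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$, and $\|f\|_{B^\alpha_p}=\sup_j2^{j\alpha}\|\Delta_jf\|_{L^p}$. We use Bernstein's inequalities \cite{BCD} freely. The ball with centre $c$ and radius $R$ is $\sB_R(c)$. Norms $\|\cdot\|_{L^m}$ refer to $\Omega$.
\item Functions of $(t,x)$ are extended by zero for $t>1$. Such a function is \emph{smooth} if it and all its spatial derivatives belong to $L^q_tL^\infty_x$.
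\item For a smooth drift $b$, $X^{s,x}$ is the solution started from $x$ at time $s$ and driven by the increments of the noise under consideration. We set
\[
F^{s,x}[h]_t=\int_s^th_r(X^{s,x}_r)\,\dd r,\qquad L=F^{s,x}[\nabla b],
\]
and drop $s,x$ when they are clear. The increment of $F[h]$ over an interval $I$ is $F[h]_I$.
\item $[f]_{\rho;I}$ is the $\rho$-variation seminorm on $I$, which is subadditive in $I$, and $|f|_{\rho;I}=\sup_I|f|+[f]_{\rho;I}$. For $\rho<2$, Young's inequality bounds $\int f\,\dd g$ by $C|f|_\rho[g]_2$ and by $C|f|_2[g]_\rho$; the indefinite integral obeys the same bounds in the variation seminorm used for $g$.
\item Let $\rho\in(1,2)$ and $\tilde\rho\in\{\rho,2\}$, and consider on $I=[s,t]$ the linear equation
\begin{equation}\label{eq:linear}
Y=z+\int_s^\cdot\dd L_r\,Y_r.
\end{equation}
If $[L]_{\rho;I}\le1$, then $|Y|_{\tilde\rho}\le C|z|_{\tilde\rho}$ by \cite[Lemma B.2]{GG}. In general, let $\mathsf N$ be the least number of intervals in a partition of $I$ on each of which $[L]_\rho\le1$. Iterating and enlarging $C$, we get
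\begin{equation}\label{eq:young}
|Y|_{\tilde\rho}\le\Lambda|z|_{\tilde\rho},\qquad|Y-z|_\rho\le\Lambda[L]_\rho|z|_{\tilde\rho},\qquad\Lambda:=C^{\mathsf N}.
\end{equation}
\end{itemize}

\section{A priori estimates and averaging}\label{sec:apriori}

In this section $b$ is smooth. No constant will depend on its smoothness.

\subsection{The bootstrap hypothesis}

\begin{lemma}\label{lem:JN}
Let $|I|\le1$ and $\eps>0$. Let $L$ be a continuous adapted process with $\E_s[L]_{\rho;[s,t]}\le A|t-s|^\eps$ for all $[s,t]\subset I$. Then for every $m<\infty$,
\[
\big\|[L]_{\rho;I}\big\|_{L^m}\le C_mA|I|^\eps,\qquad\|\Lambda\|_{L^m}\le C(m,A,\eps,\rho,d).
\]
\end{lemma}

\begin{proof}
Let $I=[s,t]$ and $\omega=A|I|^\eps$. For every stopping time $\varsigma$ with values in $I$ we have $\E_\varsigma[L]_{\rho;[\varsigma,t]}\le\omega$. This is clear if $\varsigma$ takes finitely many values, and follows in general by approximation from above. Given $a>0$, let $\varsigma_0=s$ and $\varsigma_{k+1}=\inf\{r\geq\varsigma_k:[L]_{\rho;[\varsigma_k,r]}\ge a\}\wedge t$. Markov's inequality gives $\PP(\varsigma_k<t\,|\,\cF_s)\le(\omega/a)^k$. On $\{\varsigma_k=t\}$ we have $[L]_{\rho;I}\le ka$, so the choice $a=2\omega$ yields the first bound.

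Given $\lambda>0$, split $I$ into $n$ equal parts, where $An^{-\eps}\le e^{-\lambda}/2$. Apply the above with $a=1$ on each part. Successive conditioning gives $\E e^{\lambda\mathsf N}\le(2e^\lambda)^n$.
\end{proof}

Fix $\rho\in(1,2)$ and $\eps\in(0,1)$. Define
\[
\omega_b(u)=\sup\E\big[F^{S,x}[\nabla b]\big]_{\rho;[S,S+u]},
\]
where the supremum is over all $S\ge0$, $x\in\R^d$ and noises started at $S$. By \ref{N1}, $\omega_b$ is subadditive. For $T\le1$, the bootstrap hypothesis is
\begin{equation}\label{eq:H}
\omega_b(u)\le2u^\eps\qquad\text{for all }u\le T.\tag{H$_T$}
\end{equation}

\begin{lemma}\label{lem:conseq}
Assume \eqref{eq:H}. Let the noise be started at $S$, let $u\le T$ and $S\le s\le t\le S+u$. Then, along $X^{s,x}$ on $[s,t]$, for every $m<\infty$,
\[
\big\|[L]_\rho\big\|_{L^m}\lesssim u^\eps,\qquad\|\Lambda\|_{L^m}\lesssim1,\qquad\|X^{s,x}_t-\E X^{s,x}_t\|_{L^m}\lesssim u^H,
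\]
and $\E_s|X^{s,x}_t-X^{s,y}_t|\lesssim|x-y|$.
\end{lemma}

\begin{proof}
The first two bounds follow from \ref{N1} and Lemma \ref{lem:JN}. The Jacobian $\nabla_xX^{s,x}$ solves \eqref{eq:linear} with $z=\Id$, which gives the last one. The derivative of $X^{s,x}$ under the shift $W\to W+\int k$ solves \eqref{eq:linear} with $z=g^k-g^k_s$. By \eqref{eq:young} and \ref{N2}, the Malliavin derivative of $X^{s,x}_t$ has norm at most $C\Lambda u^H$. The Gaussian Poincar\'e inequality in $L^m$ gives the third bound.
\end{proof}

\subsection{Averaging at a single frequency}

In this subsection we assume \eqref{eq:H} and $p\ge2$. Fix $\kappa\in(0,1)$, a noise $B$ started at $S$, and numbers $\ell\in(0,1]$ and $\theta$ with
\[
\ell^{1/H}\le\theta\le\ell^\kappa\wedge(T/2).
\]
Set $I_*=[S+\theta,S+2\theta]$ and
\[
R=\ell^{-\kappa}\theta^H,\qquad\eta=\ell^{\kappa\eps/2},\qquad\tau=\begin{cases}\ell^{1/H},&H<1,\\ \ell\,\theta^{1-H},&H>1.\end{cases}
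\]
Here $\tau$ is the time that the noise needs to cross a cell of size $\ell$, at a distance $\theta$ from its starting time. Hidden constants depend only on $H,d,p,\rho,\eps,\kappa$ and on the exponents $m,M$ below. We write $C_0$ for constants depending only on $H$ and $d$.

Let $\cA_\ell$ be the space of real $h\in L^2_tL^p_x$ with spatial spectrum in $\{1/2\le\ell|\xi|\le2\}$, and put $\|h\|_I=\|h\|_{L^2(I;L^p)}$. For $a=1,\dots,d$, let $h^a$ be obtained from $h$ by the Fourier multiplier $-\ii\xi_a/(\ell|\xi|^2)$. The maps $h\mapsto h^a$ and $h\mapsto\ell\partial_ah$ preserve $\cA_\ell$ and are bounded for each $\|\cdot\|_I$. Moreover,
\begin{equation}\label{eq:bernstein}
h=\ell\sum_a\partial_ah^a,\qquad\|h_r\|_{L^\infty}\lesssim\ell^{-d/p}\|h_r\|_{L^p}.
\end{equation}
The two lemmas below follow from the last bound if $\ell$ is bounded away from zero, so we may assume that $\ell$ is small.

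We call an event \emph{negligible} if its probability is $O(\ell^M)$ for every $M$. Since $\theta^\eps\le\eta^2$, Lemma \ref{lem:conseq} shows that, on subintervals of $[S,S+2\theta]$ and for each $x$ and $r$, the event
\begin{equation}\label{eq:good}
[L]_\rho\le\eta,\qquad|X^{s,x}_r-\E X^{s,x}_r|\le R
\end{equation}
has negligible complement. By \eqref{eq:bernstein} and Lemma \ref{lem:conseq}, the random variables estimated below have moments bounded by a fixed power of $\ell^{-1}$, times the relevant norms of $h$. Negligible events thus contribute $O(\ell^M)$ times these norms, with $M$ as large as we please.

We first average over the initial point.

\begin{lemma}\label{lem:averaged}
For all $h\in\cA_\ell$ and $c\in\R^d$,
\[
R^{-d}\,\E\int_{\sB_R(c)}\big[F^{S+\theta,x}[h]\big]_{2;I_*}^2\,\dd x\lesssim\ell^{-C_0\kappa}\,\tau\,\theta^{-2Hd/p}\,\|h\|_{I_*}^2.
\]
\end{lemma}

\begin{proof}
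Let $K$ be the power of two with $1/2<\eta K\le1$; note that $K\le\ell^{-\kappa}$. Partition $I_*$ into intervals of length $u_n=\theta K^{-n}$, called intervals of generation $n$. Let $Q_n$ be the least constant such that
\[
R^{-d}\,\E\int_{\sB_R(c)}\big[F^{s,x}[h]\big]_{2;I}^2\,\dd x\le Q_n\|h\|_I^2
\]
for all $c\in\R^d$, $h\in\cA_\ell$ and $I=[s,t]$ of generation $n$. We have to bound $Q_0$.

\emph{Step 1 (change of variables).} Let $s\le r$ be in $I_*$ and let $x\in\sB_{2R}(c)$. On the event $\Omega_x$ given by \eqref{eq:good}, we have $\det\nabla_xX^{s,x}_r\ge1/2$ by \eqref{eq:young}, and $X^{s,x}_r\in\sB_{CR}(\E X^{s,c}_r)$ by Lemma \ref{lem:conseq}. The map $x\mapsto X^{s,x}_r$ is a diffeomorphism. Hence, for every random function $G\ge0$,
\begin{equation}\label{eq:change}
\E\int_{\sB_{2R}(c)}\one_{\Omega_x}G(X^{s,x}_r)\,\dd x\lesssim\sup_{c'}\E\int_{\sB_R(c')}G(y)\,\dd y.
\end{equation}
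Take $G=h_r^2$, and use $[F[h]]_{2;I}^2\le|I|\int_Ih_r(X_r)^2\,\dd r$, H\"older's inequality and $R\ge\theta^H$. This gives
\begin{equation}\label{eq:base}
Q_n\lesssim u_n\theta^{-2Hd/p}.
\end{equation}

Now fix $I=[s,t]$ of generation $n$ and a centre $c$. Let $I_i=[s_i,s_{i+1}]$, $1\le i\le K$, be the children of $I$. Write $u=u_{n+1}$, $F=F^{s,x}$, and $\|G\|_*^2=R^{-d}\E\int_{\sB_{2R}(c)}G^2\,\dd x$. The flow property and \eqref{eq:change}, with $r=s_i$, give
\begin{equation}\label{eq:child}
\big\|[F[f]]_{2;I_i}\big\|_*^2\lesssim\bar Q\,\|f\|_{I_i}^2\quad\text{for all }f\in\cA_\ell,\qquad\bar Q:=Q_{n+1}+\ell^M.
\end{equation}

\emph{Step 2 (almost orthogonality).} Let $w$ be smooth with $\one_{\sB_1(0)}\le w\le\one_{\sB_2(0)}$. Put $\bE G=R^{-d}\E\int G\,w((x-c)/R)\,\dd x$ and $F_i=F[h]_{I_i}$. With $C_1=\max\{1,2/H\}$, we claim that if $u\ge\ell^{-C_1\kappa}\tau$, then
\begin{equation}\label{eq:orth}
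|\bE F_iF_k|\lesssim\frac{\bar Q\,\|h\|_{I_i}\|h\|_{I_k}}{1+|k-i|}.
\end{equation}
For $k=i$ this follows from \eqref{eq:child}, so let $k>i$.

Put $\vartheta=|I|$ if $H<1$, and $\vartheta=\theta$ if $H>1$. Choose $\psi\in C_c^\infty((0,3))$ with $\psi(z)=z-1$ on $[1,2]$, and set $g_r=\vartheta\psi((r-s+\vartheta)/\vartheta)$. Then $g_r=r-s$ on $I$. Since $s-\vartheta\ge S$, \ref{N3} gives $B=\tilde B+\zeta g$ with $\zeta\sim\mathcal N(0,\sigma^2\Id)$ and $\sigma\asymp\vartheta^{H-1}$. The assumption on $u$ implies
\begin{equation}\label{eq:speed}
u\sigma\gtrsim\ell^{1-\kappa}.
\end{equation}
For $H>1$ this is immediate. For $H<1$ we have $u\sigma\gtrsim u^H/K\ge\ell^{1-2\kappa}/K$.

Regard $X=X^{s,x}$ as a smooth function of $(x,\zeta)$, and consider the vector fields
\[
D_a=\partial_{\zeta_a}-(s_i-s)\,\partial_{x_a},\qquad a=1,\dots,d.
\]
They change the velocity of the path while keeping its position at time $s_i$ almost fixed. More precisely, the matrix $Y=(D_aX)_a$ solves \eqref{eq:linear} on $I$ with $z_r=(r-s_i)\Id$. By \eqref{eq:young}, off a negligible event,
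\begin{equation}\label{eq:Y}
Y_r=(r-s_i)\Id+\mathcal E_r,\qquad|\mathcal E|_{\rho;I}\lesssim\eta|I|=\eta Ku\le u.
\end{equation}
In particular $|Y|_{\rho;I_i}\lesssim u$. Since $D_aF_i=\sum_{a'}\int_{I_i}Y^{a'a}\,\dd F[\partial_{a'}h]$, Young's inequality and \eqref{eq:child} give
\begin{equation}\label{eq:DF}
\frac\ell u\|D_aF_i\|_*\lesssim\bar Q^{1/2}\|h\|_{I_i}.
\end{equation}

Next define $f^a_r=\frac u{r-s_i}h^a_r\one_{I_k}(r)$ and $G_a=F[f^a]_{I_k}$. Then $f^a\in\cA_\ell$ and $\|f^a\|_{I_k}\lesssim\|h\|_{I_k}/(k-i)$. By \eqref{eq:bernstein} and \eqref{eq:Y},
\[
F_k=\frac\ell u\sum_aD_aG_a-\mathcal R,\qquad\mathcal R=\frac1u\sum_{a,a'}\int_{I_k}\mathcal E^{a'a}\,\dd F[\ell\partial_{a'}f^a].
\]
Using Young's inequality and \eqref{eq:child} again,
\begin{equation}\label{eq:GR}
\|G_a\|_*+\|\mathcal R\|_*\lesssim\bar Q^{1/2}\|h\|_{I_k}/(k-i).
\end{equation}
This takes care of $\bE F_i\mathcal R$. In the other terms we integrate by parts in $\zeta$ and $x$:
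\begin{align*}
\frac\ell u\,\bE[F_iD_aG_a]={}&-\frac\ell u\,\bE[G_aD_aF_i]+\bE\Big[\frac{\ell\zeta_a}{u\sigma^2}F_iG_a\Big]\\
&+\frac{\ell(s_i-s)}{uR}\,R^{-d}\,\E\int F_iG_a\,(\partial_aw)\Big(\frac{x-c}R\Big)\,\dd x.
\end{align*}
Off a negligible event $|\zeta|\le\ell^{-\kappa}\sigma$, and then $\ell|\zeta|/(u\sigma^2)\lesssim1$ by \eqref{eq:speed}. Also, $\ell(s_i-s)/(uR)\le\ell K/R\le1$. So \eqref{eq:child}, \eqref{eq:DF}, \eqref{eq:GR} and the Cauchy--Schwarz inequality give \eqref{eq:orth}.

\emph{Step 3 (induction on scales).} We use the Rademacher--Menshov decomposition. Any subinterval of $I$ consists of at most two pieces of children and a union of consecutive children. This union splits into dyadic blocks of children, with at most two blocks of each size. By Minkowski's inequality,
\[
[F[h]]_{2;I}\lesssim\Big(\sum_i[F[h]]_{2;I_i}^2\Big)^{1/2}+\sum_{l=0}^{\log_2K}\Big(\sum_{|P|=2^l}\Big|\sum_{i\in P}F_i\Big|^2\Big)^{1/2},
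\]
where $P$ runs over the dyadic blocks in $\{1,\dots,K\}$. For each $l$, the $\bE$-expectation of the sum over $P$ is at most $\sum_{i,k}|\bE F_iF_k|$. By \eqref{eq:orth}, this is $\lesssim\bar Q\log K\,\|h\|_I^2$. Consequently,
\[
Q_n\lesssim(\log K)^3(Q_{n+1}+\ell^M)\qquad\text{whenever }u_{n+1}\ge\ell^{-C_1\kappa}\tau.
\]
Let $n_*$ be the first $n$ for which the last condition fails. Then $u_{n_*}\le\ell^{-(C_1+1)\kappa}\tau$. Moreover, $n_*$ is bounded independently of $\ell$, because $K\asymp\ell^{-\kappa\eps/2}$ and $\tau\ge\ell\wedge\ell^{1/H}$. Iterating $n_*$ times and using \eqref{eq:base} for $n=n_*$ proves the lemma.
\end{proof}

The noise on $[S,S+\theta]$ performs the average over the initial point for us.

\begin{lemma}\label{lem:fixed}
For all $h\in\cA_\ell$ and $x\in\R^d$,
\[
\E\big[F^{S,x}[h]\big]_{2;I_*}\lesssim\ell^{-C_0\kappa}\,\tau^{1/2}\,\theta^{-Hd/p}\,\|h\|_{I_*}.
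\]
\end{lemma}

\begin{proof}
Put $s=S+\theta$, $X=X^{S,x}$ and $G(y)=[F^{s,y}[h]]_{2;I_*}$. We must bound $\E G(X_s)$. Apply \ref{N3} with $g=\psi((\cdot-S)/\theta)$, where $\psi=1$ on $[1,2]$. Then $B=\tilde B+\zeta g$, and the density of $\zeta$ is bounded by $C\theta^{-Hd}$. As $g$ is constant on $I_*$, the function $G$ depends only on $\tilde B$. Write $X_s=\Xi(\zeta)$, where $\Xi$ is a smooth map determined by $\tilde B$.

The derivative of $X$ in $\zeta$ solves \eqref{eq:linear} with $z=g\,\Id$. For each $y\in\R^d$, the process $B+yg$ is again a noise started at $S$. So \eqref{eq:young} and Lemma \ref{lem:conseq} give $\|\nabla\Xi(\zeta+y)-\Id\|_{L^m}\lesssim\eta^2$, uniformly in $y$. Integrate the $m$-th power over $|y|\le2R$ and restrict to the event $\{|\zeta|\le R\}$, which is independent of $\Xi$ and has negligible complement. We obtain
\[
R^{-d}\,\E\int_{\sB_R(0)}|\nabla\Xi-\Id|^m\lesssim\eta^{2m}\qquad\text{for every }m.
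\]
Hence, for each fixed $m$, the event $\Omega_0=\{\int_{\sB_R(0)}|\nabla\Xi-\Id|^m\le\eta^mR^d\}$ has negligible complement.

Let $\lambda=\ell^MR$, and choose $m>d$ so that $Md/m<\kappa\eps/2$. On $\Omega_0$, Morrey's inequality gives, for $y,y'\in\sB_R(0)$ with $|y-y'|\ge\lambda$ and for small $\ell$,
\[
|\Xi(y)-\Xi(y')-(y-y')|\le C\eta\,\ell^{-Md/m}|y-y'|\le\tfrac12|y-y'|.
\]
Therefore the preimage in $\sB_R(0)$ of any ball of radius $\lambda$ has diameter at most $4\lambda$.

Let $U$ be uniform on $\sB_\lambda(0)$ and independent of everything else. It follows that, on $\Omega_0$ and conditionally on $\tilde B$, the law of $X_s+U$ restricted to $\{|\zeta|\le R\}$ has a density bounded by $C\theta^{-Hd}$. Off a negligible event, $X_s+U\in\sB_{2R}(\E X_s)$. Thus
\[
\E G(X_s+U)^2\lesssim\theta^{-Hd}\,\E\int_{\sB_{2R}(\E X_s)}G(y)^2\,\dd y+\ell^M\|h\|_{I_*}^2.
\]
Since $\theta^{-Hd}=\ell^{-\kappa d}R^{-d}$, Lemma \ref{lem:averaged} bounds the right-hand side as required. Finally, by Lemma \ref{lem:conseq},
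\[
\E|G(X_s+U)-G(X_s)|\lesssim\lambda\int_{I_*}\|\nabla h_r\|_{L^\infty}\,\dd r\lesssim\ell^{M-2-d/p}\|h\|_{I_*},
\]
which is smaller than the claimed bound when $M$ is large.
\end{proof}

\subsection{Closing the bootstrap}

We return to general $p\in[1,\infty]$ and $q\in(1,\infty]$.

\begin{prop}\label{prop:boot}
Let $\beta<\nu$. There are $\rho\in(1,2)$, $\eps\in(0,1/q')$ and $C$, depending only on $H,d,p,q,\beta$, such that \eqref{eq:H} implies
\[
\E\big[F^{S,x}[h]\big]_{\rho;[S,S+u]}\le Cu^{2\eps}\|h\|_{L^q_tB^{-\beta}_p}
\]
for all smooth $h$, all $u\le T$, all $S,x$, and all noises started at $S$.
\end{prop}

\begin{proof}
Let $\rho$ and $\eps$ be arbitrary for now. We first show that if $h$ has spectrum in $\{1/2\le\ell|\xi|\le2\}$, then for every $\kappa'>0$,
\begin{equation}\label{eq:block}
\E[F[h]]_{2;[S,S+u]}\lesssim\ell^{\nu-\kappa'}\|h\|_{L^q_tL^p_x}.
\end{equation}

Suppose that $p,q\ge2$ and $\|h\|_{L^q_tL^p_x}=1$. Cut $[S,S+u]$ into $O(\ell^{-\kappa})$ intervals $[S',S'+u']$ with $u'\le\ell^\kappa$. Cut each of these into $O(\log(2/\ell))$ intervals $[S'+\theta,S'+2\theta]$, with $\theta=2^{-k}u'\ge\ell^{1/H}$, $k\geq1$, and an initial interval of length at most $2\ell^{1/H}$. By \eqref{eq:bernstein}, the initial interval contributes at most $C\ell^{1/(q'H)-d/p}$. By \ref{N1} and Lemma \ref{lem:fixed}, each of the others contributes at most
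\[
C\ell^{-C_0\kappa}\,\tau^{1/2}\theta^{1/2-1/q-Hd/p}.
\]
For fixed $\ell$, the expression $\tau^{1/2}\theta^{1/2-1/q-Hd/p}$ is a monomial in $\theta$. It equals $\ell^{1/(q'H)-d/p}$ at $\theta=\ell^{1/H}$ and $\ell^{1/(2(H\wedge1))}$ at $\theta=1$, so it is at most $\ell^\nu$. Taking $\kappa$ small proves \eqref{eq:block}.

If $p<2\le q$, apply the case $p=2$ together with $\|h_r\|_{L^2}\lesssim\ell^{-d(1/p-1/2)}\|h_r\|_{L^p}$.

If $q<2$, then by Bernstein's inequality it suffices to get the bound $\ell^{1/(q'H)-\kappa'}$ when $\|h\|_{L^q_tL^\infty_x}=1$. Split $h$ according to whether $\|h_r\|_{L^\infty}$ exceeds $\ell^{-1/(qH)}$. The large part has $L^1_tL^\infty_x$ norm at most $\ell^{1/(q'H)}$. The small part has $L^2_tL^\infty_x$ norm at most $\ell^{(1/2-1/q)/H}$, and the case $(p,q)=(\infty,2)$ gains a factor $\ell^{1/(2H)-\kappa'}$. This completes the proof of \eqref{eq:block}.

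We also have the trivial bound $[F[h]]_{1;[S,S+u]}\lesssim u^{1/q'}\ell^{-d/p}\|h\|_{L^q_tL^p_x}$. Choose $\lambda\in(0,1)$ and $\kappa'>0$ so small that
\[
\beta':=(1-\lambda)(\nu-\kappa')-\lambda d/p>\beta,
\]
and set $1/\rho=(1+\lambda)/2$ and $2\eps=\lambda/q'$. Since $[f]_\rho\le[f]_1^\lambda[f]_2^{1-\lambda}$, a general smooth $h$ satisfies
\[
\E\big[F[\Delta_jh]\big]_{\rho;[S,S+u]}\lesssim u^{2\eps}2^{-j(\beta'-\beta)}\|h\|_{L^q_tB^{-\beta}_p}.
\]
For $j=0$ this follows from the trivial bound alone. Summing over $j$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:apriori}
Assume \eqref{eq:A} and let $\beta\in(1-\alpha,\nu)$. There is $\rho\in(1,2)$ such that, for smooth $b$ and $h$, the noise $B^H$, all $(s,x)$ and all $m<\infty$,
\[
\Big\|\big[F^{s,x}[h]\big]_{\rho;[s,1]}\Big\|_{L^m}\lesssim\|h\|_{L^q_tB^{-\beta}_p},\qquad\|\Lambda\|_{L^m}\lesssim1.
\]
Here $\Lambda$ is the factor in \eqref{eq:young} along $X^{s,x}$ on $[s,1]$. The constants depend on $b$ only through a bound on $\|b\|_{L^q_tB^\alpha_p}$.
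\end{theorem}

\begin{proof}
Take $\rho,\eps,C$ from Proposition \ref{prop:boot}. Since $\|\nabla b\|_{L^q_tB^{-\beta}_p}\lesssim\|b\|_{L^q_tB^\alpha_p}$, we can choose $T_*\le1/2$, depending only on the given bound, with $C\|\nabla b\|_{L^q_tB^{-\beta}_p}T_*^\eps\le1$. If \eqref{eq:H} holds for some $T\le T_*$, the proposition gives $\omega_b(u)\le u^\eps$ for $u\le T$. By subadditivity, \eqref{eq:H} then holds with $2T$ in place of $T$.

On the other hand, $\omega_b(u)\le u^{1/q'}\|\nabla b\|_{L^q_tL^\infty_x}$ and $\eps<1/q'$. So \eqref{eq:H} holds for $T=2^{-k}T_*$ with $k$ large, and hence for $T=T_*$. The proposition, \ref{N1} and subadditivity now yield
\[
\E_r[F[h]]_{\rho;[r,t]}\lesssim|t-r|^{2\eps}\|h\|_{L^q_tB^{-\beta}_p}\qquad\text{for all }[r,t]\subset[s,1].
\]
Apply Lemma \ref{lem:JN} to $F[h]$ and to $F[\nabla b]$.
\end{proof}

\section{Stability and flow regularity}\label{sec:flow}

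In Sections \ref{sec:flow}--\ref{sec:distributional} we assume \eqref{eq:A}. Fix $\beta\in(1-\alpha,\nu)$ such that $\mu:=\alpha+\beta-1<1$; note that $\mu>0$. Let $\rho$ be as in Theorem \ref{thm:apriori}.

\begin{lemma}\label{lem:stability}
For smooth $b,\tilde b$, the solutions started at time $s$ from $x,\tilde x$ satisfy
\[
\big\||X-\tilde X|_{\rho;[s,1]}\big\|_{L^m}\lesssim|x-\tilde x|+\|b-\tilde b\|_{L^q_tB^{-\beta}_p}.
\]
\end{lemma}

\begin{proof}
Let $X^\lambda$ be the solution with drift $\lambda b+(1-\lambda)\tilde b$ and initial point $\lambda x+(1-\lambda)\tilde x$. Then $\partial_\lambda X^\lambda$ solves \eqref{eq:linear} along $X^\lambda$, with $z=x-\tilde x+F[b-\tilde b]$. Use \eqref{eq:young} and Theorem \ref{thm:apriori}, and integrate over $\lambda\in[0,1]$.
\end{proof}

Write $X^n_t(x)=\Phi^n_{0\to t}(x)$, $J^n=\nabla_xX^n$, $\bar J^n=(J^n)^{-1}$ and $F^n[h]=\int_0^\cdot h_r(X^n_r(x))\,\dd r$.

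\begin{prop}\label{prop:pathwise}
There is $\delta>0$ such that the following holds almost surely. For all $n$ and $x$,
\begin{equation}\label{eq:rate}
|X^{n+1}(x)-X^n(x)|_\rho\le C(\omega)2^{-n(1+\mu/2)}(1+|x|)^{1/2}.
\end{equation}
The sequences $J^n$ and $\bar J^n$ converge locally $\delta$-H\"older in $x$, with values in the space normed by $|\cdot|_\rho$. For all $i\ge1$ and $\kappa>0$, locally uniformly in $x$,
\begin{equation}\label{eq:higher}
\big[F^n[\nabla^ib^n]\big]_\rho=O(2^{n(i-1+\kappa)}).
\end{equation}
\end{prop}

\begin{proof}
For $\lambda\in[0,1]$, the drifts $b^{n,\lambda}=b^n+\lambda\Delta_{n+1}b$ are bounded in $L^q_tB^\alpha_p$. In the norm of $L^q_tB^{-\beta}_p$,
\[
\|\Delta_{n+1}b\|\lesssim2^{-n(1+\mu)},\qquad\|\nabla\Delta_{n+1}b\|\lesssim2^{-n\mu},\qquad\|\nabla^ib^{n,\lambda}\|\lesssim2^{n(i-1)}\quad(i\ge1).
\]
Let $X$ and $J$ be the solution and the Jacobian for $b^{n,\lambda}$. The processes $J$, $\partial_\lambda X$, $\nabla_xJ$ and $\partial_\lambda J$ solve \eqref{eq:linear}, with $z$ equal respectively to
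\[
\Id,\quad F[\Delta_{n+1}b],\quad\int\dd F[\nabla^2b^{n,\lambda}](J,J),\quad\int\dd F[\nabla\Delta_{n+1}b]\,J+\int\dd F[\nabla^2b^{n,\lambda}](\partial_\lambda X,J).
\]
By \eqref{eq:young} and Theorem \ref{thm:apriori}, their $|\cdot|_\rho$ norms are of order $1$, $2^{-n(1+\mu)}$, $2^n$ and $2^{-n\mu}$ in every $L^m$, uniformly in $x$. The inverse $\bar J$ solves $\dd\bar J=-\bar J\,\dd L$, so it is of order $1$ too. The identity $\partial\bar J=-\bar J(\partial J)\bar J$ shows that its derivatives obey the same bounds as those of $J$.

Let $U_n(x)$ be any one of
\[
2^{n(1+\mu)}(X^{n+1}-X^n),\quad2^{n\mu}(J^{n+1}-J^n),\quad2^{n\mu}(\bar J^{n+1}-\bar J^n),\quad2^{-n(i-1)}F^n[\nabla^ib^n].
\]
We have shown that $|U_n(x)|_\rho$ is $O(1)$ and $|\nabla_xU_n(x)|_\rho$ is $O(2^{Cn})$ in every $L^m$, with $C$ independent of $m$. Given $\kappa>0$, interpolation provides $\delta>0$ such that
\[
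\big\||U_n(x)-U_n(y)|_\rho\big\|_{L^m}\lesssim2^{\kappa n/2}|x-y|^{2\delta}\qquad\text{for every }m.
\]
Apply Kolmogorov's criterion on unit cubes, with $m$ large, and take a union bound over $n$ and over the cubes. Almost surely, the $C^\delta$ norm of $U_n$ on $\sB_1(y)$ is then at most $C(\omega)2^{\kappa n}(1+|y|)^{1/2}$ for all $n$ and $y$. All the claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} i), iii), iv)]
By Proposition \ref{prop:pathwise}, $\Phi^n_{0\to t}$ converges in $C^{1+\delta}_{\mathrm{loc}}$, uniformly in $t$, to a map $\Phi_{0\to t}$ whose Jacobian is everywhere invertible. By \eqref{eq:rate} and $b^0\in L^q_tL^\infty_x$,
\[
\sup_{n,t}|\Phi^n_{0\to t}(x)-x|\le C(\omega)(1+|x|)^{1/2}.
\]
So $\Phi_{0\to t}$ is a proper local diffeomorphism of $\R^d$, and hence a global one by Hadamard's theorem. The same bound shows that the inverses of $\Phi^n_{0\to t}$ are locally bounded, uniformly in $n$ and $t$. They therefore converge to $\Phi_{0\to t}^{-1}$ locally uniformly in $(t,x)$. So do their gradients, which equal $\bar J^n_t\circ(\Phi^n_{0\to t})^{-1}$.

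It follows that $\Phi^n_{s\to t}=\Phi^n_{0\to t}\circ(\Phi^n_{0\to s})^{-1}$ converges as claimed to $\Phi_{s\to t}:=\Phi_{0\to t}\circ\Phi_{0\to s}^{-1}$. This is a flow of $C^{1+\delta}_{\mathrm{loc}}$ diffeomorphisms, and it is adapted because each $\Phi^n$ is. The moment bound in i) and the estimate iii) follow from Theorem \ref{thm:apriori}, Lemma \ref{lem:stability} and Fatou's lemma.

The Cameron--Martin space of $B^H$ embeds into the paths of finite $2$-variation; see \cite{FV} for $H<1/2$, while for $H\ge1/2$ it embeds into the paths of bounded variation. By \eqref{eq:young}, the Malliavin derivative of $\Phi^n_{s\to t}(x)$ thus has norm at most $C\Lambda$. By Lemma \ref{lem:stability}, $\Phi^n_{s\to t}(x)$ converges in every $L^m$. An $L^m$ limit of random variables bounded in $\mathbb D^{1,m}$, $m>1$, belongs to $\mathbb D^{1,m}$ with the same bound \cite[Lemma 1.5.3]{Nua}. This proves iv).
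\end{proof}

\section{Strong well-posedness for functional drift}\label{sec:functional}

Solutions need not be adapted, so we require an estimate that holds for all perturbations of bounded variation at once.

\begin{lemma}\label{lem:krylov}
Let $b$ be functional and $R\in\N$. There are random variables $\epsilon_n\in[0,\infty]$, with $\liminf_n\epsilon_n=0$ almost surely, such that
\[
\int_s^t|b_r-b^n_r|(B^H_r+\varphi_r)\,\dd r\le\epsilon_n\big(1+[\varphi]_{1;[s,t]}\big)
\]
for all $[s,t]\subset[0,1]$ and all continuous $\varphi$ of bounded variation with $|\varphi|\le R$ and $|B^H+\varphi|\le R$ on $[s,t]$.
\end{lemma}

\begin{proof}
For smooth $f$, let $Tf_t(x)=\int_0^tf_r(B^H_r+x)\,\dd r$ and $\|Tf\|_R=\sup_{t,|x|\le R}(|Tf_t(x)|+|\nabla Tf_t(x)|)$. By the chain rule,
\[
\int_s^tf_r(B^H_r+\varphi_r)\,\dd r=Tf_t(\varphi_t)-Tf_s(\varphi_s)-\int_s^t\nabla Tf_r(\varphi_r)\cdot\dd\varphi_r.
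\]
The right-hand side is at most $2\|Tf\|_R(1+[\varphi]_1)$.

Let $\alpha'\in(1-\nu,1)$, and choose $\beta'\in(1-\alpha',\nu)$ with $\mu'=\alpha'+\beta'-1<1$. In $L^q_tB^{-\beta'}_p$, the functions $f(\cdot+x)$ and $\nabla f(\cdot+x)$ are bounded and $\mu'$-H\"older in $x$, with constant $C\|f\|_{L^q_tB^{\alpha'}_p}$. Theorem \ref{thm:apriori} with zero drift and Kolmogorov's criterion give
\[
\E\|Tf\|_R\lesssim_R\|f\|_{L^q_tB^{\alpha'}_p}.
\]
It now suffices to find smooth $f_{n,k}\ge0$ such that
\begin{equation}\label{eq:majorant}
\liminf_kf_{n,k}\ge|b-b^n|\ \text{ on }[0,1]\times\sB_R(0),\qquad\lim_n\sup_k\|f_{n,k}\|_{L^q_tB^{\alpha'}_p}=0.
\end{equation}
Indeed, by Fatou's lemma, $\epsilon_n=2\liminf_k\|Tf_{n,k}\|_R$ then satisfies the claimed inequality, and $\E\epsilon_n\to0$.

If $\alpha>0$, take $\alpha'\in(0\vee(1-\nu),\alpha)$. Let $f_{n,k}$ be the mollification of $\sum_{n<j\le k}|\Delta_jb|$ at scale $1/k$, with a nonnegative kernel. The first part of \eqref{eq:majorant} holds by our choice of representative. Interpolation between $L^p$ and $W^{1,p}$ gives $\||\Delta_jb|\|_{L^q_tB^{\alpha'}_p}\lesssim2^{j(\alpha'-\alpha)}$, and hence the second part.

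If $\alpha=0$ and $b\in L^q_tL^p_x$, take $\alpha'=0$. The condition $\nu>1$ is open, and only the values of $b-b^n$ on $\sB_R(0)$ matter. So, for this part of the argument, we may replace infinite values of $p$ or $q$ by large finite ones. Then $\one_{\sB_R(0)}|b-b^n|\to0$ in $L^q_tL^p_x$. Write this function as a countable positive combination of indicators of bounded Borel sets, and replace each set by a slightly larger open one. This gives a lower semicontinuous majorant whose norm is larger by at most $2^{-n}$. Let $f_{n,k}$ be nonnegative, compactly supported smooth functions which increase to it as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} ii) for functional drift]
Fix a realisation for which part i) holds and Lemma \ref{lem:krylov} holds for all $R$. Fix $(s,x)$. All the paths below stay in a bounded set, so one value of $R$ suffices. We restrict the indices $n,k$ to a subsequence along which $\epsilon_n\to0$ and $\epsilon_n\le1/4$.

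\emph{Existence.} Let $X^n=\Phi^n_{s\to\cdot}(x)$, $X=\Phi_{s\to\cdot}(x)$ and $\varphi^n=X^n-B^H$. For fixed $k$,
\[
[\varphi^n]_1=\int_s^1|b^n_r(X^n_r)|\,\dd r\le\|b^k\|_{L^1_tL^\infty_x}+(\epsilon_n+\epsilon_k)(1+[\varphi^n]_1).
\]
So $[\varphi^n]_1$ is bounded, and $X-B^H$ has bounded variation. The lemma now gives $\int_s^1|b_r(X_r)|\,\dd r<\infty$ and
\[
\int_s^1|b^n_r(X^n_r)-b_r(X_r)|\,\dd r\lesssim\epsilon_n+\epsilon_k+\int_s^1|b^k_r(X^n_r)-b^k_r(X_r)|\,\dd r.
\]
Letting $n\to\infty$ and then $k\to\infty$ shows that $X$ is a solution.

\emph{Uniqueness.} Let $X$ be any solution. Then $X-B^H$ has bounded variation. For $r<r'$, Gr\"onwall's lemma gives
\[
|X_{r'}-\Phi^n_{r\to r'}(X_r)|\le\exp\Big(\int_r^{r'}\|\nabla b^n_v\|_{L^\infty}\,\dd v\Big)\int_r^{r'}|b_v-b^n_v|(X_v)\,\dd v.
\]
By part i), the maps $\Phi^n_{r'\to t}$ are locally Lipschitz, uniformly in $n,r',t$. Telescope $r\mapsto\Phi^n_{r\to t}(X_r)$ along partitions of $[s,t]$ with mesh tending to zero. We get
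\[
|X_t-\Phi^n_{s\to t}(x)|\le C\int_s^t|b_v-b^n_v|(X_v)\,\dd v\le C\epsilon_n\big(1+[X-B^H]_1\big),
\]
with $C$ independent of $n$. Hence $X_t=\Phi_{s\to t}(x)$.
\end{proof}

\section{Strong well-posedness for distributional drift}\label{sec:distributional}

\begin{proof}[Proof of Theorem \ref{thm:main} ii) for distributional drift]
Fix a realisation for which Proposition \ref{prop:pathwise} holds, and fix $(s,x)$. Constants may depend on these. The path $\Phi^n_{s\to\cdot}(x)$ is the restriction to $[s,1]$ of $X^n(x_n)$, where the points $x_n=(\Phi^n_{0\to s})^{-1}(x)$ form a bounded sequence. We evaluate $J^n$, $\bar J^n$ and $F^n$ at $x_n$.

Let $X$ be a continuous path with $X_s=x$, and suppose that $Z=X-\Phi^n_{s\to\cdot}(x)$ has finite $2$-variation. With $e^n$ as in Definition \ref{def:sol}, Taylor's formula gives
\begin{equation}\label{eq:taylor}
Z=\int_s^\cdot\dd F^n[\nabla b^n]\,Z+\mathcal Q+e^n,\qquad\mathcal Q=\sum_{i=2}^k\frac1{i!}\int_s^\cdot\dd F^n[\nabla^ib^n]\,Z^{\otimes i}+\mathcal R.
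\end{equation}
By Bernstein's inequality, $[\mathcal R]_1\lesssim_k2^{nC}(2^n\sup|Z|)^{k+1}$, with $C$ independent of $k$. Given $a>0$, choose $k$ large and use \eqref{eq:higher} with $\kappa=a/2$. For every $t\in[s,1]$, this shows that
\begin{equation}\label{eq:Q}
|Z|_{2;[s,t]}\le2^{-n(1+a)}\quad\Longrightarrow\quad[\mathcal Q]_{2;[s,t]}\lesssim2^{-n(1+3a/2)}.
\end{equation}

\emph{Existence.} Take $X=\Phi_{s\to\cdot}(x)$. By \eqref{eq:rate} and the local bounds on $\bar J^n$, the points $x_n$ converge at rate $2^{-n(1+\mu/2)}$. By \eqref{eq:rate} and the local bounds on $J^n$, it follows that $|Z|_2\lesssim2^{-n(1+\mu/2)}$. Let $a=\mu/3$. Then \eqref{eq:taylor}, \eqref{eq:Q} and \eqref{eq:higher} with $i=1$ yield $[e^n]_2\lesssim2^{-n(1+a/2)}$. So $X$ is a solution.

\emph{Uniqueness.} Let $X$ be a solution with exponent $\sigma$, and put $a=\sigma/2$. For large $n$, $Z$ has finite $2$-variation, since $Z-e^n$ has bounded variation. Variation of constants in \eqref{eq:taylor} gives
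\[
Z_t=J^n_t\int_s^t\bar J^n_r\,\dd(\mathcal Q+e^n)_r.
\]
The norms $|J^n|_\rho$ and $|\bar J^n|_\rho$ are bounded. So, by \eqref{eq:Q}, the bound $|Z|_{2;[s,t]}\le2^{-n(1+a)}$ implies $|Z|_{2;[s,t]}\le C2^{-n(1+3a/2)}$. The function $t\mapsto|Z|_{2;[s,t]}$ is continuous and vanishes at $s$. For large $n$, the bound therefore persists up to $t=1$. Letting $n\to\infty$ gives $X=\Phi_{s\to\cdot}(x)$.
\end{proof}

\section{Non-uniqueness below the threshold}\label{sec:counter}

We now prove Theorem \ref{thm:counter}. If $p<2$ and $Hd\ge1$, the minimum in \eqref{eq:nu} is attained by its first term. So we are in one of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\alpha<1-\frac1{q'H}+\frac dp$;
\item $p\ge2$ and $\alpha<1-\frac1{2(H\wedge1)}$;
\item $p<2$, $Hd<1$ and $\alpha<1-\frac1{2H}+d(\frac1p-\frac12)$.
\end{enumerate}
The drift acts in stages, indexed by large integers $k$, which accumulate at time $0$. Stage $k$ amplifies a separation of size $\ell_k$ to one of size $\ell_{k-1}$.

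\subsection{Construction of the drift}

Let $\kappa\in(0,1/2)$ be small, and set
\[
\ell_k=2^{-k^2},\qquad R_k=\ell_k^{1-\kappa},\qquad\lambda_k=\ell_k^\kappa,\qquad\sigma_k=k^3\ell_{k-1}=2^{O(k)}\ell_k.
\]
Note that factors $2^{O(k)}$ are dominated by any negative power of $\ell_k$. Fix a smooth $\chi$ with $\one_{\sB_1(0)}\le\chi\le\one_{\sB_2(0)}$. The remaining parameters are as follows, with $\delta_k$ a power of two:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
&\delta_k\asymp&t_k&\Theta_k(x)&v_k&m_k\\\hline
\text{(a)}&\ell_k^{1/H+\kappa}&\delta_k&\chi(x/R_k)&R_k^d&t_k\\
\text{(b)}&\ell_k^{1/(H\wedge1)+\kappa}&2^{-k}&\chi(x)&1&t_k\\
\text{(c)}&\ell_k^{1/H+\kappa}&2^{-k}&\chi(x)\sum_{z\in\lambda_k\mathbb Z^d}\chi((x-z)/R_k)&(R_k/\lambda_k)^d&t_kv_k
\end{array}
\]
The support of the envelope $\Theta_k$ has volume $O(v_k)$, and $|\nabla^i\Theta_k|\lesssim R_k^{-i}$. Stage $k$ occupies $\cI_k=[t_k,2t_k)$, which we divide into intervals $I_{k,i}$ of length $\delta_k$. Define $A_k>0$ by
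\[
A_k^2\delta_km_k=\sigma_k^2.
\]
Let $\be_k$ be the first coordinate vector for odd $k$ and the second one for even $k$. Let $\xi_{k,i}$ be complex random variables whose real and imaginary parts are independent standard Gaussians, all independent of $W$. For all sufficiently large $k$, put
\[
b_t(x)=A_k\,\Theta_k(x)\operatorname{Re}\big(\xi_{k,i}\,e^{\ii x\cdot\be_{k+1}/\ell_k}\big)\,\be_k,\qquad t\in I_{k,i},
\]
and let $b_t=0$ at all other times. We drop the index $k$ when it is fixed.

Let us check the regularity of $b$. The function $f=\Theta e^{\ii x\cdot\be/\ell}$ satisfies $\|\Delta_jf\|_{L^p}\lesssim_N(2^j\ell)^{-N}v^{1/p}$ for every integer $N$. For $N\ge0$ this follows by differentiation. For $N<0$, iterate the identity
\[
\Theta e^{\ii x\cdot\be/\ell}=-\ii\ell\,\partial_\be\big(\Theta e^{\ii x\cdot\be/\ell}\big)+\ii\ell(\partial_\be\Theta)e^{\ii x\cdot\be/\ell},
\]
whose last term gains a factor $\ell^\kappa$. Hence $\|f\|_{B^\alpha_{p,1}}\lesssim\ell^{-\alpha}v^{1/p}$. By the Borel--Cantelli lemma, $\max_i|\xi_{k,i}|=O(k)$ almost surely. Therefore
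\begin{equation}\label{eq:norm}
\|b\|_{L^q(\cI_k;B^\alpha_{p,1})}\lesssim kA_k\ell_k^{-\alpha}v_k^{1/p}t_k^{1/q}=2^{O(k)}\ell_k^{\gamma}.
\end{equation}
As $\kappa\to0$, the exponent $\gamma$ tends in the three cases to
\[
1-\alpha-\frac1{q'H}+\frac dp,\qquad1-\alpha-\frac1{2(H\wedge1)},\qquad1-\alpha-\frac1{2H}+d\Big(\frac1p-\frac12\Big).
\]
We fix $\kappa$ so that $\gamma>0$. Then $b\in L^q_tB^\alpha_{p,1}$ almost surely.

Let $U_k$ be the $R_k$-neighbourhood of the support of $\Theta_k$.

\begin{lemma}\label{lem:visits}
There are constants $c,C>0$ and an almost surely finite $k_0=k_0(B^H)$ such that, for $k\ge k_0$:
\begin{enumerate}[label=\roman*)]
\item the oscillation of $B^H$ on each $I_{k,i}$ is at most $\ell_k$;
\item $\Theta_k(B^H_r)=1$ throughout at least $cm_k/\delta_k$ of the intervals $I_{k,i}$;
\item $\int_{\cI_k}\one_{U_k}(B^H_r)\,\dd r\le Cm_k$.
\end{enumerate}
\end{lemma}

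\begin{proof}
Almost surely, $B^H$ is H\"older continuous of every order below $H\wedge1$, and $|B^H_t|=O(t^{H'})$ for every $H'<H$. This proves the lemma in cases (a) and (b), and part i) in case (c).

In case (c), let $f$ be the indicator of the $aR$-neighbourhood of $\lambda\mathbb Z^d$, where $a\in\{1/2,3\}$. Its mean $\bar f$ is comparable to $v$, and its Fourier coefficients are bounded by $\bar f$. Conditionally on $\cF_s$, the variable $B^H_r$ is Gaussian with variance proportional to $(r-s)^{2H}$. Hence
\[
|\E_sf(B^H_r)-\bar f|\le\bar f\sum_{n\in\mathbb Z^d\setminus\{0\}}e^{-c'|n|^2(r-s)^{2H}/\lambda^2}\lesssim\bar f\lambda^d(r-s)^{-Hd}.
\]
In particular, $\E|f(B^H_s)-\bar f|\lesssim\bar fs^{-Hd}$. Since $Hd<1$, expanding the square gives
\[
\E\Big(\int_{\cI_k}(f(B^H_r)-\bar f)\,\dd r\Big)^2\lesssim\bar f^2\lambda_k^d.
\]
The series $\sum_k\lambda_k^d/t_k^2$ converges. So, almost surely, $\int_{\cI_k}f(B^H_r)\,\dd r\asymp m_k$ for large $k$. The case $a=3$ gives iii). The case $a=1/2$ gives ii), by i) and because $|B^H|\le1$ near time $0$.
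\end{proof}

\subsection{One stage}

Let $X$ and $Y$ be two solutions, and write $\varphi^X=X-B^H$ and $\varphi^Y=Y-B^H$. We say that the pair is \emph{ready for stage $k$} if
\[
|\varphi^X|,|\varphi^Y|\le\sigma_k,\qquad\big|e^{\ii(X-Y)\cdot\be_{k+1}/\ell_k}-1\big|\ge k^{-2}.
\]
Stage $k$ \emph{succeeds} if $|\varphi^X|,|\varphi^Y|\le\sigma_{k-1}$ on $\cI_k$ and the pair is ready for stage $k-1$ at time $2t_k$. Readiness is preserved between stages, where $b=0$.

\begin{lemma}\label{lem:stage}
Condition on $B^H$ and on the variables $\xi_{j,i}$ with $j>k$. Suppose that $k\ge k_0$ is large and that the pair is ready for stage $k$ at time $t_k$. Then the stage fails with conditional probability $O(k^{-2})$.
\end{lemma}

\begin{proof}
Let $\varphi$ be $\varphi^X$ or $\varphi^Y$. During the stage only $\varphi\cdot\be_k$ changes. Let $s_i$ be the left endpoint of $I_i$, and put $a=A\delta$. Call $I_i$ \emph{active} if $B^H$ comes within distance $R/2$ of the support of $\Theta$ during $I_i$. By Lemma \ref{lem:visits} i) and iii), at most $Cm/\delta$ intervals are active. Note that $a^2m/\delta=\sigma^2$.

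Define
\[
c_i(y)=A\int_{I_i}\Theta(B^H_r+y)\,e^{\ii(B^H_r+\varphi_{t_k})\cdot\be_{k+1}/\ell}\,\dd r.
\]
Then $|c_i(y)|\le a$ and $|c_i(y)-c_i(0)|\lesssim a|y|/R$. Let $\iota$ be the first $i$ with $|\varphi_{s_i}|>k^2\sigma$. For large $k$ we have $k^2\sigma<R/2$. So if $i<\iota$ and $I_i$ is not active, then $\varphi$ is constant on $I_i$ and $c_i(0)=0$. If $I_i$ is active, then $|\varphi_r-\varphi_{s_i}|\le a|\xi_i|$ on $I_i$, and the increment of $\varphi\cdot\be_k$ over $I_i$ is
\[
\operatorname{Re}\big(\xi_ic_i(\varphi_{s_i})\big)+r_i,\qquad|r_i|\lesssim a^2|\xi_i|^2/R.
\]

All the following sums are over active $i<\iota$. The partial sums of $\operatorname{Re}(\xi_ic_i(\varphi_{s_i}))$ form a martingale with variance $O(\sigma^2)$. The partial sums of $\operatorname{Re}(\xi_i(c_i(\varphi_{s_i})-c_i(0)))$ form a martingale with variance $O((k^2\sigma^2/R)^2)$. Moreover, $\E\sum a^2|\xi_i|^2\lesssim\sigma^2$ and $\E\sum|r_i|\lesssim\sigma^2/R$. Observe that $k^2\sigma^2/R=2^{O(k)}\ell^{1+\kappa}$.

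By the inequalities of Doob and Markov, the following holds off an event of probability $O(k^{-2})$. The first martingale and all the terms $a|\xi_i|$ are bounded by $k\sigma$, while the second martingale and $\sum|r_i|$ are bounded by $\ell/2$. In that case the threshold $k^2\sigma$ is never exceeded, and $|\varphi|\le4k\sigma_k\le\sigma_{k-1}$ on $\cI_k$. Furthermore, the total increment of $\varphi\cdot\be_k$ differs from $\sum_i\operatorname{Re}(\xi_ic_i(0))$ by at most $\ell$.

Apply this to both solutions. Up to an error of at most $2\ell_k$, the increment of $(X-Y)\cdot\be_k$ is a centred Gaussian variable $G$ with variance
\[
\big|e^{\ii(X-Y)_{t_k}\cdot\be_{k+1}/\ell}-1\big|^2\sum_i\Big|A\int_{I_i}\Theta(B^H_r)\,e^{\ii B^H_r\cdot\be_{k+1}/\ell}\,\dd r\Big|^2.
\]
By Lemma \ref{lem:visits} i) and ii), at least $cm/\delta$ terms of this sum are at least $a^2/4$. The variance is therefore at least $ck^{-4}\sigma_k^2/4\ge\ell_{k-1}^2$ for large $k$. Consequently, uniformly in $z\in\R$,
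\[
\PP\big(|e^{\ii(z+G)/\ell_{k-1}}-1|\le2(k-1)^{-2}\big)\lesssim k^{-2}.
\]
Since $2\ell_k/\ell_{k-1}\le(k-1)^{-2}$, the pair is ready for stage $k-1$ off an event of probability $O(k^{-2})$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $X^n$ and $Y^n$ solve \eqref{eq:SDE} with drift $b\one_{[t_n,1]}$ and initial points $0$ and $\pi\ell_n\be_{n+1}$. This pair is ready for stage $n$ at time $t_n$. Let $\cS_{n,k}$ be the event that the stages $n,n-1,\dots,k$ all succeed. By Lemma \ref{lem:stage},
\[
\sup_{n\ge k}\PP(\cS_{n,k}^c)\le\PP(k_0>k)+C/k.
\]
Choose $k_j\uparrow\infty$ so that the right-hand side is at most $4^{-j}$ at $k=k_j$. By Fatou's lemma, for almost every realisation of $\xi$,
\[
\liminf_n\sum_{j:\,k_j\le n}2^j\,\PP(\cS_{n,k_j}^c\,|\,\xi)<\infty.
\]
Fix such a realisation for which also $\max_i|\xi_{k,i}|=O(k)$. The drift is now deterministic and belongs to $L^q_tB^\alpha_{p,1}$. Along a subsequence of $n$, we have $\PP(\cS_{n,k_j}^c)\le C2^{-j}$ whenever $k_j\le n$.

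On $\cS_{n,k}$,
\begin{equation}\label{eq:separation}
|X^n_{2t_k}-Y^n_{2t_k}|\ge(k-1)^{-2}\ell_{k-1}.
\end{equation}
The initial distance tends to zero and the drifts are bounded in norm. So \eqref{eq:separation} already shows that the stability estimate fails.

On $\cS_{n,k}$, the paths $X^n-B^H$ and $Y^n-B^H$ are bounded by $\sigma_{k-1}$ on $[0,2t_k]$. On $[t,1]$ they are uniformly Lipschitz, for every $t>0$. Hence the laws of $(X^n,Y^n,B^H,W)$ are tight along our subsequence. Let $(X,Y,B^H,W)$ be a limit point. Then $X_0=Y_0=0$. Both processes solve the equation on every $[t,1]$ with $t>0$, because $b$ is bounded and Lipschitz in space there.

The increments of $W$ after time $t$ are independent of the past of $(X^n,Y^n,W)$, and this property passes to the limit. So $B^H$ is an fBm for the joint filtration. The condition \eqref{eq:separation} is closed, so $\PP(X\equiv Y)\le C2^{-j}$ for every $j$. Thus $X\ne Y$ almost surely.

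Finally, let $\alpha\ge0$. Passing to the limit in the closed conditions that define success, we find that almost surely $|X-B^H|\le\sigma_{k-1}\le R_k$ on $\cI_k$ for all large $k$. By Lemma \ref{lem:visits} iii),
\[
\int_{\cI_k}|b_r(X_r)|\,\dd r\lesssim kA_km_k.
\]
In case (a) the right-hand side equals $k\sigma_k$. In cases (b) and (c) it is bounded by the middle expression in \eqref{eq:norm}, since $m_k=t_kv_k$, $t_k,v_k\le1$ and $\alpha\ge0$. In all cases it is summable in $k$. The same applies to $Y$.
\end{proof}

\end{document}
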